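\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Cubic tangencies as first bifurcations]{Cubic tangencies as robust first bifurcations of hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37C29, 37G25; Secondary: 37D20, 37D30}
\keywords{Cubic tangency, first bifurcation, boundary of hyperbolicity, Kupka-Smale diffeomorphism, Anosov diffeomorphism}

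\begin{abstract}
We show that hyperbolicity can be lost in a robust way while nothing happens to periodic orbits.
The first theorem gives an open piece of the boundary of the set of Axiom A diffeomorphisms without cycles on $S^2\times\T^2$ where all periodic points are hyperbolic, hyperbolicity fails through cubic tangencies, and Kupka-Smale diffeomorphisms are generic.
Thus, in an open set of arcs, the first bifurcation of a generic arc is not periodic.
The second theorem gives an open piece with the same properties in the boundary of the set of symplectic Anosov diffeomorphisms of $\T^4$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

A cubic tangency between invariant manifolds of periodic points is a degeneracy of codimension two.
Kiriki and Soma \cite{KS1} showed that its generic two-parameter unfoldings contain persistent contact-making and contact-breaking tangencies as well as strange attractors, and later found such cubic tangencies in the H\'enon family \cite{KS2}.
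Cubic tangencies also enter the problem of describing how hyperbolicity breaks down, because the first contact of two foliations of a surface cannot be quadratic.
Bonatti, D\'{\i}az and Vuillemin \cite{BDV} and Enrich \cite{E} found cubic heteroclinic tangencies on the boundary of the Anosov diffeomorphisms, and Carvalho \cite{Ca} found homoclinic ones.
In these examples the tangent leaves belong to periodic points, so a generic one-parameter family never meets them.
The main result of this paper is that cubic tangencies do occur as the first bifurcation for an open set of one-parameter families.

Let us recall the problem and what is known about it.
Denote by $\cH$ the open set of Axiom A diffeomorphisms without cycles on a closed manifold, that is, of diffeomorphisms whose chain recurrent set is hyperbolic.
If an arc $\{f_t\}$ starts in $\cH$ and leaves it, its \emph{first bifurcation} is the first map $f_t\notin\cH$.
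We call this bifurcation \emph{periodic} if $f_t$ has a non-hyperbolic periodic point, or a chain recurrent point where invariant manifolds of periodic points meet non-transversely.
The question whether the first bifurcation of a generic arc is always periodic goes back to the bifurcation theory of Newhouse and Palis \cite{NP}, see also \cite{NPT,PT} and the discussion in \cite{HMS1,HMS2}.
The destruction of the H\'enon horseshoe is periodic \cite{BS,CLR}, and so are the exits from the conservative Anosov diffeomorphisms studied in \cite{Pr,Li}.
See \cite{CP} for a recent treatment of first tangencies on surfaces.

The results closest to ours are due to Horita, Muniz and Sabini.
For expanding circle maps \cite{HMS1} and for Axiom A diffeomorphisms of surfaces \cite{HMS2}, they showed that Kupka-Smale maps fill a part of the boundary which has positive probability.
This part is obtained by excluding parameters, and the generic case is left open.
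The difficulty is recurrence: a periodic orbit passing near the future tangency may lose its hyperbolicity before the tangency is formed.
Here we arrange that the dynamics itself places the first tangency on a non-recurrent orbit, so that no parameter has to be excluded.

We first prove the following theorem.

\begin{mtheorem}\label{main_a}
Let $3\leq r\leq\infty$.
There exists an open set $\cU\subset\mathrm{Diff}^r(S^2\times\T^2)$ for which $\Sigma=\cU\cap\partial\cH$ is non-empty and the following hold.
\begin{enumerate}[\rm (i)]
\item Every $f\in\Sigma$ has only hyperbolic periodic points.
\item Every $f\in\cU\setminus\cH$ has a tangency in its chain recurrent set. If $f\in\Sigma$, all such tangencies are cubic.
\item The Kupka-Smale diffeomorphisms form a residual subset of $\Sigma$.
\item There is a non-empty open set of $C^r$-arcs in $\cU$ which start in $\cH$ and leave it. The first bifurcation of a generic such arc is not periodic.
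\end{enumerate}
\end{mtheorem}

Here, a \emph{tangency} may involve arbitrary stable and unstable leaves of hyperbolic sets, see Subsection \ref{ss_tangency}.
A diffeomorphism is \emph{Kupka-Smale} if its periodic points are hyperbolic and their invariant manifolds meet transversely.
Thus the question above has a negative answer in dimension four.

\begin{remark}
The tangencies of Theorem \ref{main_a} lie inside the continuation of a single basic set.
This set is a skew product over a horseshoe, as in the example of Abraham and Smale \cite{AS}.
Robust tangencies between non-periodic leaves have long been familiar.
The point of the theorem is that no periodic bifurcation comes before them.
\end{remark}

The proof of Theorem \ref{main_a} uses the gaps of the horseshoe to hold the tangency in place.
An Anosov diffeomorphism has no gaps, and our second theorem needs a different mechanism.

\begin{mtheorem}\label{main_b}
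Let $3\leq r\leq\infty$.
There exist a translation invariant symplectic form $\omega$ on $\T^4$ and an open set $\cU$ in the space of $C^r$-diffeomorphisms preserving $\omega$ for which all conclusions of Theorem \ref{main_a} hold, where $\cH$ is now the set of symplectic Anosov diffeomorphisms.
In particular, a generic arc in some open set of symplectic arcs leaves the Anosov diffeomorphisms at a Kupka-Smale map which has a cubic tangency.
\end{mtheorem}

\begin{remark}
In the proof, hyperbolicity is expressed as the positivity of a three-term recurrence, in the spirit of Aubry, MacKay and Baesens \cite{AMB}.
A linear precedent for both theorems is the work of Avila, Bochi and Yoccoz \cite{ABY}, where $SL(2,\R)$-cocycles lose uniform hyperbolicity through heteroclinic connections.
The symplectic assumption is used in an essential way in Theorem \ref{main_b}.
We do not settle the question for general Anosov diffeomorphisms, nor for surfaces.
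\end{remark}

\section{Initial settings}

\subsection{Tangencies and splitting functions}\label{ss_tangency}
Let $f$ be a diffeomorphism of a $4$-manifold with hyperbolic sets $\Lambda^-$, $\Lambda^+$.
A point $z\in W^u(\Lambda^-)\cap W^s(\Lambda^+)$ is a \emph{tangency} if $T_zW^u(z)\cap T_zW^s(z)\neq 0$.

Suppose that both leaves are surfaces and that their tangent planes meet in a line.
Write $W^s(z)$ locally as the zero set of a submersion to $\R^2$ and restrict the submersion to $W^u(z)$.
The resulting map has rank one at $z$.
Solving one of the two equations by the Implicit Function Theorem leaves a function $G$ of one variable with $G(0)=G'(0)=0$, which we call the \emph{splitting function}.
The tangency is \emph{quadratic} if $G''(0)\neq0$, and \emph{cubic} if $G''(0)=0$ and $G'''(0)\neq0$.

The same elimination applies to any $C^3$-close pair of surfaces and gives a $C^3$-close function.
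Its zeros correspond to the intersection points.
At a zero, its derivative is the determinant of the two tangent planes multiplied by a factor of constant sign.

\begin{lemma}\label{lem_generic}
In a generic $C^r$-arc of diffeomorphisms, or of symplectic diffeomorphisms, no map has a cubic tangency between invariant manifolds of hyperbolic periodic points.
\end{lemma}
\begin{proof}
This is the usual transversality argument, see \cite{NPT}.
It suffices to consider countably many compact families of small disks in such manifolds, each with a splitting function $G_t(\tau)$.
A heteroclinic orbit passes only once through a small neighborhood of one of its points.
By a perturbation supported there, we can add to $G_t$ any small polynomial of degree two.
This is also possible in the symplectic case.
Indeed, the disks are then Lagrangian, so in a suitable chart one is the zero section and the other is the graph of a differential $dh$, and a Hamiltonian perturbation adds any small function to $h$.
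For almost every such polynomial, the three equations $G=G'=G''=0$ in the two unknowns $(\tau,t)$ have no solution.
Hence each compact family imposes an open and dense condition.
\end{proof}

\subsection{Bounded vectors}
A tangent vector $\xi$ is \emph{bounded} if $\sup_{k\in\mathbb Z}\Vert Df^k\xi\Vert<\infty$.
A non-hyperbolic periodic point and a tangency both carry a non-zero bounded vector, while a hyperbolic set carries none.
We use the following converse, see \cite{SS,CFS}.

\begin{lemma}\label{lem_quasi}
If no non-zero vector over the chain recurrent set of $f$ is bounded, then $f\in\cH$.
\end{lemma}

\subsection{The model maps}

\begin{setting}\label{set}
Let $N$ be a large integer.
Let $H$ be an Axiom A diffeomorphism without cycles of a closed surface $S$, and $X$ a basic set near which $H$ is locally affine, with rates $\lambda^{\pm1}$, $\lambda\geq N^{3/2}$.
On $M=S\times\T^2$, where $\T^2=\R^2/\mathbb Z^2$, consider
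\begin{gather*}
F_t(x,y,\bar y)=\bigl(H(x),\,Ny-\bar y+\kappa_t(x,y),\,y\bigr)\qquad(0\leq t\leq2),\\
\kappa_t(x,y)=-\frac{tN}{2\pi}\chi(x)\sin2\pi y+w(x,y).
\end{gather*}
The smooth functions $\chi$ and $w$ vanish near the other basic sets of $H$.
They satisfy $0\leq\chi\leq1$ on $X$ and $|\partial_y^jw|\leq(2\pi)^{j-1}$ for $j=1,2,3$.
\end{setting}

Over $X$, the fiber maps and their inverses are $4N$-Lipschitz, and $4N<\lambda$.
Hence $X\times\T^2$ is partially hyperbolic.
The set $\cU$ will lie in a small $C^3$-neighborhood of $\{F_t:0\leq t\leq2\}$, and each $f\in\cU$ is compared with a nearby $F_t$.
Let $\Lambda$ be the maximal invariant set of $f$ in a fixed small neighborhood of $X\times\T^2$.
It has a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$, where the plane $E^c$ is close to the fiber direction \cite{HPS}.
The part of the chain recurrent set outside $\Lambda$ is hyperbolic.

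We fix $N$ first, then the model, and finally $\cU$.
The letters $c,C$ and the symbols $O(\cdot)$, $\asymp$ refer to absolute positive constants, while $C_*$ may depend on $N$ and the model.
We write $o(1)$ for a quantity which tends to zero, uniformly in points and times, as the neighborhood shrinks.

\section{The angle function}

\subsection{A three-term recurrence}
For $z\in\Lambda$, put $z_k=f^k(z)$.
A bounded vector at $z$ has no component in $E^{ss}$ or $E^{uu}$.
Use $(dy,d\bar y)$ as coordinates on $E^c$, and let $(a_{ij})$ be the matrix of $Df|E^c$ and $J$ its determinant.
Note that $a_{12}=-1+o(1)$.
For $\xi\in E^c(z)$, put $\xi_k=dy(Df^k\xi)$.
Eliminating the second coordinate, we obtain
\begin{equation}\label{rec}
\xi_{k+1}=v_k\xi_k-d_k\xi_{k-1},
\end{equation}
where $v_k=v(z_k)$, $d_k=d(z_k)$ and
\begin{equation}\label{vd}
v(z)=a_{11}(z)+\frac{a_{12}(z)\,a_{22}(z_{-1})}{a_{12}(z_{-1})},\qquad
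d(z)=\frac{a_{12}(z)\,J(z_{-1})}{a_{12}(z_{-1})}.
\end{equation}
Bounded vectors correspond exactly to bounded solutions of (\ref{rec}).
We have
$$v=N-tN\chi(x)\cos2\pi y+\partial_yw(x,y)+o(1),\qquad d=1+o(1),$$
with no error terms if $f=F_t$.

\subsection{Visits and continued fractions}
Each of our two examples comes with a set $V\subset\Lambda$, whose points are called \emph{visits}, satisfying the following condition.
\begin{enumerate}[\rm (H1)]
\item $V\cap f^{-1}(V)=\emptyset$, and $v=N+\partial_yw+o(1)$ on $\Lambda\setminus V$.
\end{enumerate}

Suppose that $z_i,\dots,z_j$ are not visits.
Let $D[i,j]$ be the value at time $j+1$ of the solution of (\ref{rec}) with $\xi_{i-1}=0$, $\xi_i=1$.
It is a tridiagonal determinant.
Adding a site at either end multiplies it by $N+O(1)$, and
$$D[i,l]=D[i,j]D[j+1,l]-d_{j+1}D[i,j-1]D[j+2,l].$$
Consequently,
\begin{equation}\label{det}
D[i,l]\asymp D[i,j]D[j+1,l],\qquad
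\frac{\partial\log D}{\partial v_k},\ \frac{\partial\log D}{\partial d_k}=O(N^{-1}).
\end{equation}

Let $z\in V$, and let $g$ and $-g'$ be the times of the next and the previous visit.
Define
$$s_g=0,\quad s_k=\frac{d_k}{v_k-s_{k+1}}\quad(0<k<g),$$
$$u_{1-g'}=0,\quad u_k=\frac{d_k}{v_{k-1}-u_{k-1}}\quad(1-g'<k\leq0).$$
If $g$ or $g'$ is infinite, take the limit of the continued fraction.
All these numbers lie in $[0,2/N]$.
Here $s_k=\xi_k/\xi_{k-1}$ for the solution vanishing at time $g$, and $u_k=d_k\xi_{k-1}/\xi_k$ for the solution vanishing at time $-g'$.
Also, $\prod_{k=1}^j(v_k-s_{k+1})\asymp D[1,j]$ by (\ref{det}), and similarly in backward time.
The \emph{angle} at $z$ is
$$\theta(z)=v_0-s_1-u_0.$$
If $z$ is the only visit of its orbit, then $\theta(z)$ is the determinant of the stable and unstable planes at $z$, up to a factor of constant sign.

Two consecutive visits $z$ and $z_g$ are said to be \emph{separated} if their angles are positive and
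\begin{equation}\label{sep}
\theta(z)\,\theta(z_g)\geq9\,\frac{\max\{1,\,d_1\cdots d_g\}^2}{D[1,g-1]^2}.
\end{equation}

\begin{lemma}[Separation Lemma]\label{lem_sep}
Suppose that any two consecutive visits of an orbit in $\Lambda$ are separated.
Then the orbit carries a non-zero bounded vector if and only if it has exactly one visit and the angle there is zero.
If the orbit is periodic, it is hyperbolic with two-dimensional unstable manifold.
\end{lemma}
\begin{proof}
Let $(\xi_k)$ be a bounded solution.
Outside $V$, we have $v>N/2$, so the maximum principle applies.
Hence $\xi=0$ if there is no visit, and otherwise $\xi$ is determined by its values at the visits.
Solving (\ref{rec}) on the two intervals adjacent to a visit $z$ gives
\begin{equation}\label{eff}
\theta(z)\,\xi_0=\frac{1}{D[1,g-1]}\,\xi_g+\frac{d_{1-g'}\cdots d_0}{D[1-g',-1]}\,\xi_{-g'},
\end{equation}
where a term is absent if the corresponding time is infinite.
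This settles the case of one visit.

If there are more visits, let $\eta_i$ be the value of $\sqrt\theta\,|\xi|$ at the $i$-th one.
By (\ref{sep}) and (\ref{eff}), we have $\eta_i\leq(\eta_{i-1}+\eta_{i+1})/3$.
Since $\eta$ is bounded, it vanishes, and so does $\xi$.

For a periodic orbit with visits, add $\tau\geq0$ to $v$ at each visit.
This preserves (\ref{sep}), so the monodromy of (\ref{rec}) never has an eigenvalue of modulus one.
Its determinant is constant and its trace tends to infinity with $\tau$.
Thus it is a saddle for all $\tau\geq0$.
A periodic orbit without visits is a saddle in $E^c$ since $v=N+O(1)$ along it.
\end{proof}

\section{From separation to the first bifurcation}

We now reduce both theorems to one estimate.
Besides (H1), our examples will satisfy the following two conditions.
\begin{enumerate}[\rm (H1)]\setcounter{enumi}{1}
\item There are locally maximal hyperbolic sets $\Lambda^\pm\subset\Lambda\setminus V$ with the following properties.
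Let $Z$ be the set of visits whose forward iterates all lie in a given isolating neighborhood of $\Lambda^+$, and whose backward iterates all lie in one of $\Lambda^-$.
These iterates are not visits.
The set $Z$ is compact, lies in the chain recurrent set, and is a union of $C^1$-tori $T$ which are graphs over the fiber and vary continuously with $f$.
Each $T$ is the transverse intersection of two $C^1$-hypersurfaces, formed by the local unstable and the local stable manifolds of its points.
For $f=F_t$, these tori are fibers on which $\chi=1$ and $w=0$.
\item Put $\Theta(f)=\min_Z\theta$.
If $\Theta(f)\geq0$, then $\theta>0$ on $V\setminus Z$ and any two consecutive visits are separated.
\end{enumerate}
The function $\Theta$ is continuous, because the continued fractions converge uniformly.
Note that $\Theta(F_0)>0>\Theta(F_2)$.

\begin{proposition}\label{prop_main}
Let $\cU$ be an open set of diffeomorphisms, or of symplectic diffeomorphisms, which lies in a sufficiently small $C^3$-neighborhood of $\{F_t\}$ and contains an arc close to this one.
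If {\rm (H1)--(H3)} hold on $\cU$, then $\Sigma=\cU\cap\partial\cH$ is non-empty and the assertions {\rm (i)--(iv)} of Theorem \ref{main_a} hold.
\end{proposition}

We begin with the order of the tangencies.

\begin{lemma}\label{lem_cubic}
If $\Theta(f)=0$, then every zero of $\theta$ in $Z$ is a cubic tangency.
\end{lemma}
\begin{proof}
At such a zero $z$, the stable and unstable planes meet in a line of $E^c$, so a splitting function $G$ is defined.

First let $f=F_t$.
In the fiber of $z$, write the local unstable curve as $\bar y=U(y)$.
Write the local stable curve as the set of points whose next $y$-coordinate is $S(y)$.
Then we may take
$$G(y)=Ny-\frac{tN}{2\pi}\sin2\pi y-U(y)-S(y).$$
The inverse of $S$ is $Ny+w(H(x),y)-S_1(y)$, where $S_1$ is the same object one step later.
By induction on the graph transform, the first three derivatives of $S$ are $O(1/N)$.
The same holds for $U$.
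Hence $G'=0$ implies $G'''=4\pi^2N+O(1)\neq0$.
Local invariant manifolds vary continuously in the $C^3$-topology.
By compactness, $G'''\neq0$ at every zero of $\theta$ in $Z$, for all $f\in\cU$.

It remains to exclude $G''(0)\neq0$.
Let $T\ni z$ be the torus in (H2), and $\gamma$ a short arc of the $C^1$-curve $W^u_{\rm loc}(z)\cap T$ through $z$.
For $z'\in\gamma$, the splitting function of $W^u_{\rm loc}(z)$ and $W^s_{\rm loc}(z')$ is $C^2$-close to $G$ and has a zero corresponding to $z'$.
If this zero were simple, there would be a second zero with derivative of the opposite sign.
Both intersection points lie in $T$, so $\theta$ would be negative at one of them.
Thus the zero is double, and $\gamma$ is tangent to the stable plane at each of its points.
The length of $f^k(\gamma)$ then tends to zero exponentially, so $\gamma\subset W^s(z)$.
This is impossible, since the zero of $G$ is isolated.
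\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
If $\Theta(f)>0$, then $f\in\cH$ by (H3) and Lemmas \ref{lem_sep} and \ref{lem_quasi}.
On each torus of $Z$, the angle is positive where $\cos2\pi y\leq0$.
So, if $\Theta(f)\leq0$, then $\theta$ has a zero in $Z$, which is a chain recurrent tangency.
Therefore
$$\cU\cap\cH=\{\Theta>0\},\qquad\Sigma\subset\{\Theta=0\}.$$
Every arc in $\cU$ close to $\{F_t\}$ starts in $\cH$ and meets $\Sigma$.

Let $f\in\Sigma$.
By Lemma \ref{lem_sep}, all periodic points are hyperbolic, and every tangency in $\Lambda$ lies on the orbit of a zero of $\theta$ in $Z$.
With Lemma \ref{lem_cubic}, this proves (i) and (ii).
The periodic points in $\Lambda$ all have the same index.
Hence any non-transverse intersection of their invariant manifolds in $\Lambda$ is a tangency, and is cubic.
Now (iv) follows from Lemma \ref{lem_generic}.

The Kupka-Smale property is a countable intersection of open conditions, each concerning finitely many periodic points and compact disks in their invariant manifolds.
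Since $\Sigma$ is a Baire space, for (iii) it suffices to show that each condition is dense in $\Sigma$.
Let $f\in\Sigma$, and let $z\in Z$ be a zero of $\theta$.
A small perturbation near $z$ which keeps its orbit and changes the derivative at $z$ makes $\theta(z)$ negative.
It can be taken Hamiltonian.
Thus there is a short arc near $f$ from $\{\Theta>0\}$ to $\{\Theta<0\}$, and we make it generic in the sense of Lemma \ref{lem_generic}.
At its first bifurcation, the given disks meet transversely at all points of $\Lambda$ and of the other hyperbolic pieces.

Any remaining heteroclinic orbit leaves a fixed isolating neighborhood of these sets.
The usual Kupka-Smale perturbation, supported outside a smaller neighborhood, makes the given disks transverse along such orbits.
Applied to the whole arc, it changes neither $\Lambda$ nor $\Theta$.
So the perturbed map still belongs to $\Sigma$.
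\end{proof}

\section{Proof of Theorem \ref{main_a}}

\subsection{Outline of the proof}
The base is a horseshoe with two corner fixed points $p$ and $q$.
The fiber dynamics is twisted most strongly over the corner where $W^u(p)$ meets $W^s(q)$.
Any other point of the horseshoe lies on one side of this corner, and its angle is larger by an amount proportional to its distance from the corner.
This distance is of order $\lambda^{-n}$ if the orbit follows $p$ or $q$ for $n$ steps.
Since $\lambda<N^2$, the gain is large enough to separate the visits.

\subsection{The horseshoe model}
Put $\lambda=N^{3/2}$.
Let $H$ be the N-shaped horseshoe map of $S^2$, whose chain recurrent set consists of a horseshoe $X$, two sinks and a source.
In coordinates $x=(x_u,x_s)$, it maps three vertical strips of $[0,1]^2$ of width $1/\lambda$ affinely onto three horizontal strips.
The middle strips are centered at $1/2$.
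The outer vertical strips $R_q$ and $R_p$ contain the fixed points $q=(0,0)$ and $p=(1,1)$, and the derivative near them is $\mathrm{diag}(\lambda,\lambda^{-1})$.
Let
$$R=R_q\cap H(R_p)=[0,\lambda^{-1}]\times[1-\lambda^{-1},1].$$
Take $w=0$, and choose $\chi$ equal to $x_s-x_u$ near $R$ and supported in a small neighborhood of $R$.

For $f\in\cU$, each orbit in $\Lambda$ has an itinerary in the three strips.
Let $V$ be the set of points with symbol $q$ at time $0$ and symbol $p$ at time $-1$.
Then (H1) holds.
For $z\in V$, let $n_+\geq1$ be the number of consecutive symbols $q$ from time $0$ on.
Let $n_-\geq1$ be the number of consecutive symbols $p$ from time $-1$ backward.
For consecutive visits, we have
\begin{equation}\label{gapA}
n_+(z)+n_-(z_g)\leq g.
\end{equation}

Let $\Lambda^+$ and $\Lambda^-$ be the continuations of the normally hyperbolic tori $\{q\}\times\T^2$ and $\{p\}\times\T^2$.
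They carry transitive Anosov dynamics.
By \cite{HPS}, $W^s(\Lambda^+)$ and $W^u(\Lambda^-)$ contain graphs $\{\varrho_+=0\}$ and $\{\varrho_-=0\}$ which cross the whole square, where $\varrho_+$ and $\varrho_-$ are $C^1$-close to $x_u$ and $1-x_s$.
Their intersection is the torus $Z=\{n_+=n_-=\infty\}$.
Since $W^u(\Lambda^+)$ meets $W^s(\Lambda^-)$, this torus lies in the chain recurrent set, and (H2) holds.

Over $R_q$, we have $\varrho_+\circ f=(\lambda+o(1))\varrho_+$.
At the points of $\Lambda$ with any other symbol, $\varrho_+\geq1/4$.
The same is true of $\varrho_-$ in backward time.
Hence
\begin{equation}\label{rho}
\varrho_\pm(z)\geq\tfrac14(2\lambda)^{-n_\pm}\qquad(z\in V).
\end{equation}

\subsection{The angle estimate}

\begin{lemma}\label{lem_A}
If $\Theta(f)\geq0$, then $\theta(z)\geq cN\bigl((2\lambda)^{-n_+}+(2\lambda)^{-n_-}\bigr)$ for all $z\in V$.
\end{lemma}
\begin{proof}
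If $t\cos2\pi y<1/2$, then $\theta(z)\geq N/4$.
So we assume that $t\cos2\pi y\geq1/2$.
The bundle $E^c$ is only H\"older continuous, and we first replace $\theta$ by a $C^1$-function.

Near $R_p\times\T^2$, the map $f$ is $C^2$-close to a hyperbolic affine map of $\R^2\times\T^2$.
Extend it to a global $C^2$-small perturbation of this affine map, and let $P^u$ be the unstable plane field of the extension.
Define a stable plane field $P^s$ in the same way from $(R_q\cap H(R_q))\times\T^2$.
The graph transforms for these fields contract by a factor at most $2N^{-2}$, while the underlying maps and their inverses expand by at most $2\lambda$.
Since $4\lambda<N^2$, the $C^1$-Section Theorem \cite{HPS,Sh} shows that $P^u$ and $P^s$ are of class $C^1$ and $C^1$-close to constant fields.

Consider planes $P$ at $z$ and $P'$ at $f(z)$ which are graphs over the $(x_u,y)$-plane and the $(x_s,\bar y)$-plane respectively.
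Give them the bases which project to the coordinate bases.
Let $\Xi(P,P')$ be the determinant of $Df(P)$ and $P'$, divided by $\pm\lambda$.
We choose the sign so that, for $f=F_t$,
$$\Xi(P,P')=v-u-s$$
whenever $P$ and $P'$ project to the $x_u$-axis and the $x_s$-axis and contain the fiber vectors $(1,u)$ and $(s,1)$.
Let $\nu<1$ be the root of $\nu+\nu^{-1}=N$.
The function $\Xi_0(z)=\Xi(P^u(z),P^s(f(z)))$ is $C^1$-close to
$$N-2\nu-tN(1-\varrho_+-\varrho_-)\cos2\pi y.$$
On $Z$, it has the sign of $\theta$, and so is non-negative.
Using $(\varrho_+,\varrho_-,y,\bar y)$ as coordinates and integrating from $Z$ to $z$, we get
\begin{equation}\label{xi0}
\Xi_0(z)\geq\tfrac N4\bigl(\varrho_+(z)+\varrho_-(z)\bigr).
\end{equation}

Let $Q^u$ be the sum of $E^{uu}(z)$ and the center line defined by $u_0$.
Let $Q^s$ be the sum of $E^{ss}(f(z))$ and the center line defined by $s_1$.
Their determinant is the product of a determinant in $E^c$ and a factor depending continuously on the splitting.
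Thus $\Xi(Q^u,Q^s)=(1+o(1))\theta(z)$.
Write
$$\Xi(Q^u,Q^s)=\Xi_0(z)+\Delta_-+\Delta_+,$$
where $\Delta_-$ is the effect of replacing $P^u$ by $Q^u$, and $\Delta_+$ that of then replacing $P^s$ by $Q^s$.

At time $-n_-$, the iterates of $Q^u$ and $P^u$ are graphs with slope at most $C_*$.
From then on, they are transported by the same contracting graph transform.
The same argument applies to $Q^s$ and $P^s$, so
$$|\Delta_\pm|\leq C_*(2N^{-2})^{n_\pm}.$$
For $F_t$, on the other hand, $\Delta_+=\nu-s_1\geq0$ and $\Delta_-=\nu-u_0\geq0$, because truncating the continued fraction for $\nu$ makes it smaller.
Hence $\Delta_\pm\geq-o(1)$.
Using the first bound for large $n_\pm$ and the second for the finitely many other values, we obtain $\Delta_\pm\geq-o(1)(2\lambda)^{-n_\pm}$.
The lemma now follows from (\ref{rho}) and (\ref{xi0}).
\end{proof}

\subsection{Proof of Theorem \ref{main_a}}

\begin{proof}[Proof of Theorem \ref{main_a}]
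By Proposition \ref{prop_main}, it remains to verify (H3).
Suppose that $\Theta(f)\geq0$.
Lemma \ref{lem_A} gives $\theta>0$ on $V\setminus Z$.
For consecutive visits, the same lemma and (\ref{gapA}) give
$$\theta(z)\theta(z_g)\geq c^2N^2(2\lambda)^{-g}.$$
The right-hand side of (\ref{sep}) is at most $9N^2(4/N^2)^g$.
So (\ref{sep}) holds if $c^2\geq9(8/\sqrt N)^g$.
This is true for all $g\geq2$ when $N$ is large.
\end{proof}

\section{Proof of Theorem \ref{main_b}}

\subsection{Outline of the proof}
Now the base is an Anosov map, and the position of the tangency is held by the term $w$.
Near a horseshoe $K^+$, the base offers a choice of four symbols, and one of them always lowers $v$ by a definite amount.
A visit whose future leaves $K^+$ after $n$ steps can therefore be compared with a point of $Z$ whose angle is smaller by about $N^{-2n}$.
A second horseshoe $K^-$ does the same for the past.
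This gain has exactly the order required in (\ref{sep}), with no exponential room.
The symplectic structure controls the product $d_1\cdots d_g$, and a forced delay between $K^+$ and $K^-$ supplies the constant.

\subsection{The symplectic model}
Let $H=B$ be a power of $\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)$ acting on $S=X=\T^2$.
Choose the power so that $\lambda\geq N^{400}$ and $B$ has a locally maximal set $K$ conjugate to the full shift on the nine symbols $0,\pm1,\dots,\pm4$.
Let $K^+$ and $K^-$ be the subshifts on the positive and the negative symbols.

Take a small isolating block $L$ for $K$, that is, a compact neighborhood with $B^{-1}(L)\cap L\cap B(L)\subset\mathrm{Int}\,L$, see \cite{FR}.
It is a disjoint union of pieces $L_a$, one for each symbol.
If the $B$-orbits $(x_k)$ and $(\hat x_k)$ lie in the same pieces for $-n'<k<n$, then
\begin{equation}\label{shadow}
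|x_k-\hat x_k|\leq C_*(\lambda^{k-n}+\lambda^{-k-n'})\qquad(-n'\leq k\leq n).
\end{equation}
Choose smooth functions $\psi_a:\T^2\to[0,1]$ supported in $L_a$, whose sum equals $1$ on $B^{-1}(L)\cap L\cap B(L)$.
Put $\psi^\pm=\sum_{\pm a>0}\psi_a$ and
\begin{align*}
\chi(x)&=\psi_0(x)\prod_{i=1}^7\psi^+(B^ix)\,\psi^-(B^{-i}x),\\
w(x,y)&=\frac1{2\pi}\sum_{\pm}\Bigl(\prod_{|i|\leq3}\psi^\pm(B^ix)\Bigr)\sum_{\pm a>0}\psi_a(x)\sin\Bigl(2\pi y+\frac{a\pi}2\Bigr).
\end{align*}

The maps $F_t$ are not symplectic, but they are limits of symplectic maps.
For a large integer $\ell$, let $\omega=\ell\,dx_1\wedge dx_2+dy\wedge d\bar y$.
Consider the Hamiltonian $h_t(x,y)$ with $\partial_yh_t=\pm\kappa_t$, where the sign is chosen so that $\dot{\bar y}=-\kappa_t$.
Its flow keeps $y$ fixed and moves $x$ with speed at most $C_*/\ell$.
Following its time-one map by the linear map $(x,y,\bar y)\mapsto(Bx,Ny-\bar y,y)$, we get a symplectic arc within $C^3$-distance $C_*/\ell$ of $\{F_t\}$.
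Let $\cU$ be the $1/\ell$-neighborhood of this arc among symplectic maps, in the $C^3$-topology.
Thus $o(1)$ now refers to $\ell\to\infty$.
Since volume is preserved, every point is chain recurrent, and $f\in\cH$ means that $f$ is Anosov.

For $f\in\cU$, the slope of $E^c$ over the fiber is at most $C_*/\ell$.
Hence $\omega|E^c=\rho\,dy\wedge d\bar y$ with $\rho=1+o(1)$, and $J=\rho/\rho\circ f$.
By (\ref{vd}), products of $d$ along orbits telescope, and
\begin{equation}\label{prod}
\tfrac12\leq d_i\cdots d_j\leq2\qquad\text{for all }i\leq j.
\end{equation}

\subsection{Skew product coordinates}
We use the following known facts on $C^2$-small perturbations of the skew products $F_t$.
There is a continuous map $\pi:\T^4\to\T^2$, uniformly close to the projection, with $\pi\circ f=B\circ\pi$.
Its fibers are $C^1$-tori tangent to $E^c$ and are graphs over the coordinate $Y=(y,\bar y)$.
The preimages of local stable and unstable lines of $B$ are $C^1$-hypersurfaces \cite{HPS}.
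Since $\lambda\geq N^{400}$, both $E^c$ and the inverse of the homeomorphism $z\mapsto(\pi(z),Y)$ are $\frac12$-H\"older, with uniform constants \cite{PSW1,PSW2,IN}.

From now on, $x$ denotes $\pi(z)$.
In the coordinates $(x,Y)$, the map $f$ is a skew product over $B$, and its fiber maps and their inverses are $4N$-Lipschitz.
The fiber maps, their inverses, and the functions $v$ and $d$ are uniformly $\frac14$-H\"older in $(x,Y)$.
They are also uniformly close to the corresponding objects for $F_t$.
By interpolation,
\begin{equation}\label{holder}
\text{the differences from the model have $\tfrac18$-H\"older norm }o(1).
\end{equation}

Let $V=\{\chi(x)>0\}$ and $\Lambda^\pm=\pi^{-1}(K^\pm)$.
Let $Z$ be the union of the fibers over those points of $K$ which have the symbol $0$ at time $0$, positive symbols afterwards and negative symbols before.
Then (H1) and (H2) hold.

For $z\in V$, let $j_\pm$ be the least $j\geq1$ with $\psi^\pm(x_{\pm j})<1$, and put $n_\pm=j_\pm-3$.
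Since $x_i\in L$ for $|i|\leq7$, we have $n_\pm\geq4$.
Moreover, $\chi(x)<1$ is possible only if $\min\{n_+,n_-\}=4$, and $z\in Z$ if and only if $n_+=n_-=\infty$.
Between consecutive visits $z$ and $z_g$, the first $j_+(z)-1$ symbols are positive and the last $j_-(z_g)-1$ are negative.
Therefore
\begin{equation}\label{gapB}
(n_+(z)+1)+(n_-(z_g)+1)\leq(g-1)-2.
\end{equation}

\subsection{The angle estimate}
For $z\in V$, put $D_+=D[1,n_++1]$ and $D_-=D[-n_--1,-1]$, with $D_\pm=\infty$ if $n_\pm=\infty$.

\begin{lemma}[Comparison Lemma]\label{lem_B}
If $\Theta(f)\geq0$, then $\theta(z)\geq c\,(D_+^{-2}+D_-^{-2})$ for all $z\in V$.
\end{lemma}
\begin{proof}
As before, we may assume that $t\cos2\pi y\geq1/2$ and $z\notin Z$.
We treat the case $n_+\leq n_-$, the other case being symmetric.
Put
$$n=n_+,\qquad n'=\min\{n_-,2n\},\qquad\Delta=1-\chi(x).$$
If $\Delta>0$, then $n,n'\leq8$.

\smallskip
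\emph{Step 1: the coefficients along $z$.}
Write $c_a(y)=\cos(2\pi y+a\pi/2)$, and let $m(y)$ be the minimum of $c_a(y)$ over $a=1,\dots,4$.
Then $m(y)\leq-0.7$.
Let $a_k$ be the symbol of $x_k$.
At the points $z_k$, the model value of $v$ is
\begin{itemize}
\item $N$ for $1\leq k\leq3$,
\item $N+c_{a_k}(y_k)$ for $4\leq k<n$,
\item at least $N+m(y_n)$ for $k=n$,
\item $N$ for $k=n+1$.
\end{itemize}
For the last case, recall that $x_{n+2}\in L$ and $\psi^+(x_{n+3})<1$.
So either $\psi^+(x_{n+3})=0$, or $x_{n+4}\notin L$ by the choice of the $\psi_a$.
In both cases $w$ vanishes over $x_{n+1}$.

\smallskip
\emph{Step 2: a competitor in $Z$.}
We choose $\hat z=(\hat x,Y)\in Z$ with the same fiber coordinate $Y$ as $z$.
For $-n'<k<n$, give $\hat x$ the symbols of $x$.
At time $n$, choose a positive symbol $a$ with $c_a(y_n)=m(y_n)$.
At time $n+1$, choose a positive symbol which attains $m$ at the point
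$$Ny_n-\bar y_n+\tfrac1{2\pi}\sin(2\pi y_n+a\pi/2).$$
This is the value of $\hat y_{n+1}$ predicted by the model from $Y_n$.
If $n'=n_-$, make the corresponding two choices of negative symbols in backward time.
The remaining symbols are arbitrary, positive in the future and negative in the past.
Quantities attached to $\hat z$ are marked by hats.

Since $n'\geq n/2$, the estimate (\ref{shadow}) gives $|x_k-\hat x_k|\leq C_*\lambda^{(k-n)/2}$ for $0\leq k\leq n$.
The model fiber maps over $x_k$ and $\hat x_k$ coincide for $0<k<n$, and differ by at most $N\Delta$ for $k=0$.
By (\ref{holder}) and induction, the distances $\delta_k=|Y_k-\hat Y_k|$ satisfy
\begin{equation}\label{delta}
\delta_k\leq(4N)^k\Delta+o(1)\,\lambda^{(k-n)/16}\qquad(0\leq k\leq n).
\end{equation}

Put $e_k=v_k-\hat v_k+(\hat d_k-d_k)/s_k$.
By Step 1, (\ref{holder}) and (\ref{delta}),
\begin{equation}\label{ek}
|e_k|\leq\epsilon_k\quad(1\leq k<n),\qquad e_n\geq-\epsilon_n,\qquad e_{n+1}\geq0.7-\epsilon_{n+1},
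\end{equation}
where
$$\epsilon_k=C(4N)^k\Delta+o(1)\,\lambda^{(k-n)/128}.$$
Here, when $\Delta>0$, the H\"older errors caused by $\Delta$ are absorbed in the second term because $n\leq8$.
For the same reasons, the sum of $|v_k-\hat v_k|+|d_k-\hat d_k|$ over $1\leq k\leq n+1$ is bounded by an absolute constant.

\smallskip
\emph{Step 3: comparison of the continued fractions.}
The definition of $s_k$ gives the identity
$$\hat s_k-s_k=\frac{s_k\hat s_k}{\hat d_k}\,(e_k+\hat s_{k+1}-s_{k+1}).$$
Hence, with $W_k=\prod_{i=1}^ks_i\hat s_i/\hat d_i$,
\begin{equation}\label{sum}
\hat s_1-s_1=\sum_{k=1}^jW_ke_k+W_j(\hat s_{j+1}-s_{j+1})\qquad(j\leq n+1).
\end{equation}
Each factor of $W_k$ lies between $(0.9/N)^2$ and $(1.1/N)^2$.
By (\ref{det}), (\ref{prod}) and the last sentence of Step 2, we have $W_{n+1}\asymp D_+^{-2}$.
Since $\lambda^{1/128}\geq N^3$,
$$\sum_{k=1}^{n+1}W_k\epsilon_k\leq C\Delta/N+o(1)\,W_{n+1}.$$
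Taking $j=n+1$ in (\ref{sum}) and using $|\hat s_{n+2}-s_{n+2}|\leq2/N$, we get
\begin{equation}\label{gain}
\hat s_1-s_1\geq\tfrac12W_{n+1}-C\Delta/N.
\end{equation}

The model recurrence $y_{k+1}+y_{k-1}=Ny_k+\kappa_t(x_k,y_k)$ is symmetric under time reversal, and $n\geq n'/2$.
So Steps 1--3 apply in backward time, with the two fiber coordinates exchanged.
If $n'=n_-$, they give
$$\hat u_0-u_0\geq cD_-^{-2}-C\Delta/N.$$
If $n'=2n<n_-$, we stop the analogue of (\ref{sum}) at $j=n'-1$.
Since $n\geq4$, this gives
$$\hat u_0-u_0\geq-C(1.1/N)^{4n-2}-C\Delta/N\geq-\tfrac18W_{n+1}-C\Delta/N.$$
In this case $D_-\geq D_+$, so no gain is needed from the past.

Finally, (\ref{holder}) and (\ref{shadow}) give
$$v_0-\hat v_0=tN\Delta\cos2\pi y+o(1)\lambda^{-n/16}\geq\tfrac N2\Delta-\tfrac18W_{n+1}.$$
We add the three estimates.
The terms containing $\Delta$ have a non-negative sum, and so
$$\theta(z)-\theta(\hat z)=(v_0-\hat v_0)+(\hat s_1-s_1)+(\hat u_0-u_0)\geq c\,(D_+^{-2}+D_-^{-2}).$$
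Since $\hat z\in Z$, we have $\theta(\hat z)\geq0$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main_b}}

\begin{proof}[Proof of Theorem \ref{main_b}]
Again only (H3) remains to be verified.
Suppose that $\Theta(f)\geq0$.
Lemma \ref{lem_B} gives $\theta>0$ on $V\setminus Z$.
Let $z$ and $z_g$ be consecutive visits.
By (\ref{gapB}), the sites defining $D_+(z)$ and $D_-(z_g)$ are disjoint and leave at least two sites of $[1,g-1]$ uncovered.
Thus (\ref{det}) gives
$$D[1,g-1]\geq cN^2D_+(z)D_-(z_g).$$
By Lemma \ref{lem_B},
$$\theta(z)\theta(z_g)\geq\frac{c^2}{D_+(z)^2D_-(z_g)^2}\geq\frac{c'N^4}{D[1,g-1]^2},$$
where $c'$ is an absolute constant.
In view of (\ref{prod}), this implies (\ref{sep}) as soon as $c'N^4\geq36$.
Proposition \ref{prop_main} now applies.
Since every point is chain recurrent, a first bifurcation which is not periodic is a Kupka-Smale map.
\end{proof}

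\end{document}
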